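\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\ve{\varepsilon}
\newcommand\vf{\varphi}
\newcommand\cA{{\mathcal A}}
\newcommand\cC{{\mathcal C}}
\newcommand\cD{{\mathcal D}}
\newcommand\cF{{\mathcal F}}
\newcommand\cG{{\mathcal G}}
\newcommand\cH{{\mathcal H}}
\newcommand\cL{{\mathcal L}}
\newcommand\cM{{\mathcal M}}
\newcommand\cZ{{\mathcal Z}}
\newcommand\bE{{\mathbb E}}
\newcommand\bP{{\mathbb P}}
\newcommand\bR{{\mathbb R}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\sS{{\mathsf S}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title{On Fermi acceleration for periodically moving dispersing billiards}
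\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a particle in a planar finite horizon Lorentz gas whose scatterers move and change shape periodically in time. For an open and dense set of smooth motions we show that, with probability tending to one with the initial speed, the particle accelerates forever and has speed \(t^{1+o(1)}\). This proves the Loskutov--Ryabov--Akinshin conjecture for these billiards. We also derive the energy diffusion and the asymptotic law of the speed predicted by Jarzynski and \'Swi\k{a}tecki. The main step is a linear response estimate for the energy gained at a collision. As an example we treat pulsating discs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Whether a particle bouncing between periodically moving walls can gain unlimited energy is a question that goes back to Fermi \cite{Fermi} and Ulam \cite{Ulam}. In one dimension the answer is essentially negative. For smooth motions invariant curves keep the energy bounded \cite{LL91}, and in the piecewise smooth models of \cite{dSD12} the accelerating orbits have measure zero.

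A different behavior is expected in the plane. After studying the Lorentz gas with oscillating scatterers, Loskutov, Ryabov and Akinshin \cite{LRA00} conjectured that acceleration takes place when the billiard with frozen walls is chaotic. Earlier, Jarzynski \cite{J93} had derived heuristically a diffusion equation for the energy, and Jarzynski and \'Swi\k{a}tecki \cite{JS93} had predicted an exponential distribution of velocities at large times. We refer to \cite{D08,GRT12} for reviews.

The closest rigorous result is due to Gelfreich and Turaev \cite{GT08}, who construct orbits of unbounded energy when the frozen billiards have a horseshoe. These orbits shadow prescribed periodic ones, and the construction gives no information on typical initial conditions. Accelerating sets of positive measure are known for special resonant rectangular billiards \cite{Z20,KZ23}. For dispersing billiards, loss of memory is proved in \cite{SYZ13} when the scatterers are displaced without exchanging energy with the particle. Chernov and Dolgopyat obtained diffusion limits for a heavy disc pushed by the particle \cite{CD09a} and for a fixed table in a constant field \cite{CD09b}. To our knowledge, for a periodically moving dispersing billiard neither an accelerating set of positive measure nor the energy diffusion has been established.

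Here we prove both. As an example, put discs of radius \(0.4+s(t)\) at the points of \(\bZ^2\) and discs of radius \(0.2+s(t)\) at the points of \((\frac12,\frac12)+\bZ^2\), where \(s\) is any smooth, nonconstant, \(1\)-periodic function with \(|s|\le0.01\). Let \(|Q_t|\) be the free area in one cell and let \(\gamma<1\). We show that, except for a fraction \(O(V^{-\gamma})\), the trajectories with initial speed \(V\) satisfy
\[
 |v(t)|=t^{1+o(1)},\qquad t\to\infty .
\]
On these trajectories \(\sqrt{|Q_t|}\,|v(t)|/t\) converges in law to the density \(4b^{-2}ze^{-2z/b}\), where \(b>0\) is given by a Green--Kubo formula.

The difficulty is one of linear response. At speed \(V\) the collision map is a perturbation of size \(1/V\) of a static billiard map. A collision changes the adiabatic invariant \(\sqrt{|Q_t|}\,|v|\) by a quantity of order one, whose mean is only of order \(1/V\). Recurrence or transience of the speed depends on the constant in front of \(1/V\). However, the perturbation moves the discontinuities, and a comparison with the static billiard determines this mean only up to an error larger than the mean itself.

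To go further we use the idea by which Canestrari \cite{C24} proved linear response for discontinuous perturbations of maps with a smooth invariant density (see \cite{C26} for billiards with small holes). The mass displaced by the perturbation is again carried by unstable curves, and therefore it equidistributes in its turn. We apply this to the mass that is left over when two curves at distance \(\rho\) are coupled. This mass is of order \(\rho\), and after equidistribution it gains energy at a rate of order \(1/V\). Hence, up to logarithms, the mean gains of the two curves differ by \(\rho/V\) (Lemma \ref{lem:gain}). This turns the mean gain into a regular function of the state. We then average that function along the motion and compute its average from Liouville's theorem. The function itself is never computed, and we do not need to differentiate transport coefficients with respect to the table.

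Several other ingredients are borrowed. Standard pairs and their use in averaging are due to Dolgopyat and Chernov \cite{D04,CD09a}. As in \cite{C24}, we couple curves at a positive distance and do not use stable holonomies. The use of the invariant measure to identify a drift appears in \cite{J93,DL11}. Lemma \ref{lem:nonlattice} is a weak but uniform version of the cancellation given by the contact structure, which underlies \cite{L04,Ch07,BDL18}. Section \ref{sec:acc} follows Lamperti \cite{La60,La62}. The only statistical property of billiards that we assume is Sinai's theorem that the static collision map is mixing \cite{S70,CM06}.

Section \ref{sec:setting} contains the model and the results. In Section \ref{sec:Lip} we state three propositions on standard families and deduce the regularity of the mean gain. In Section \ref{sec:LR} we compute drift and variance, and in Section \ref{sec:acc} we prove the theorems. Section \ref{sec:example} deals with nondegeneracy and with the example. The three propositions are proved in Section \ref{sec:coupling}.

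The letters \(C\) and \(c\) denote positive constants that depend only on the motion of the scatterers and may change from line to line. We write \(e(\alpha)=(\cos\alpha,\sin\alpha)\).

\section{Setting and results}\label{sec:setting}

We describe a convex scatterer \(O_a(t)\subset\bR^2\) by its support function \(h_a(\alpha,t)=\max_{q\in O_a(t)}q\cdot e(\alpha)\). We always make the following assumptions.
\begin{enumerate}
\item[(H1)] \textit{The family \(\{O_a(t)\}_a\) is \(\bZ^2\)-periodic and finite modulo \(\bZ^2\). Each \(h_a\) is \(\cC^\infty\) and \(1\)-periodic in \(t\), and the radius of curvature \(R=h_a+\partial_\alpha^2h_a\) is positive.}
\item[(H2)] \textit{At every time the scatterers are pairwise disjoint.}
\item[(H3)] \textit{At every time each straight line meets the interior of a scatterer.}
\end{enumerate}
The amplitude of the motion need not be small. Let \(Q_t\subset\bR^2/\bZ^2\) be the table at time \(t\) and \(\bar\tau_t=\pi|Q_t|/|\partial Q_t|\) its mean free path. The point \(X=X_a(\alpha,t)\) of \(\partial O_a(t)\) with outer normal \(e(\alpha)\) satisfies \(\partial_\alpha X=Re'(\alpha)\), and its normal velocity is \(u=\partial_th_a\).

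The particle moves freely and is reflected elastically in the frame of the wall. Its velocities before and after a collision can thus be written as
\[
 v^-=ue(\alpha)-we(\alpha-\vf),\qquad v^+=ue(\alpha)+we(\alpha+\vf),
\]
with \(|\vf|\le\pi/2\) and \(w=|v^\pm|+O(1)\). Let \(\cM\) be the finite union of cylinders formed by the points \(y=(a,\alpha,\vf)\), with \(a\) taken modulo \(\bZ^2\). We describe a collision by
\[
 x=(y,t,\ve),\qquad \ve=1/w .
\]
Let \(\cF\) be the collision map and \(x_k=\cF^kx\). An integer subscript \(k\) on a coordinate, or on a function of \(x\), means evaluation at \(x_k\). We define \(\tau\) by \(t_1=t+\ve\tau\).

As we check in Section \ref{ss:flights}, \(\cF\) is well defined for \(\ve\) below some \(\ve_*>0\) and extends to \(\ve=0\). There it preserves \(t\) and coincides with the billiard map \(T_t\) of the frozen table \(Q_t\). The map \(T_t\) preserves the probability \(d\nu_t=R\cos\vf\,d\alpha\,d\vf/(2|\partial Q_t|)\).

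The adiabatic invariant is \(I=w\sqrt{|Q_t|}\). By Liouville's theorem \(\cF\) preserves the flux through the walls, which is the measure
\begin{equation}\label{eq:mu}
 d\mu=w^2R\cos\vf\,d\alpha\,d\vf\,dt\,dw=2\pi\frac{w}{\bar\tau_t}\,d\nu_t\,dt\,I\,dI,\qquad t\in\bR/\bZ .
\end{equation}
The gain \(A=I\circ\cF-I\) is bounded. It extends to \(\ve=0\), where it equals
\begin{equation}\label{eq:A}
 A=\sqrt{|Q_t|}\,(u\cos\vf+u_1\cos\vf_1)+\tau\,\partial_t\sqrt{|Q_t|}.
\end{equation}
For a function \(B\) of \(x\), we write \(\nu_t(B)\) for the integral of \(B(\cdot,t,0)\). Since \(\nu_t(\tau)=\bar\tau_t\) and \(\nu_t(u\cos\vf)=-\pi\partial_t|Q_t|/(4|\partial Q_t|)\), we have
\begin{equation}\label{eq:zero}
 \nu_t(A)=0\quad\text{for every }t.
\end{equation}
Finally, we set
\[
 \sigma_t^2=\nu_t(A^2)+2\sum_{n\ge1}\nu_t(A\cdot A\circ T_t^n),\qquad
 b=\int_0^1\frac{\sigma_t^2}{\bar\tau_t\sqrt{|Q_t|}}\,dt .
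\]
We will see that the series converges and that \(\sigma_t^2\ge0\) is continuous in \(t\).

In the next two theorems the particle starts from the collision \((y,t_0,1/V)\), where \(t_0\in[0,1)\) is arbitrary and \(y\) has law \(\nu_{t_0}\).

\begin{theorem}[Fermi acceleration]\label{thm:acc}
Assume that \(b>0\) and let \(\gamma\in(0,1)\). There is \(C_\gamma\) such that, for all \(t_0\) and all \(V\ge C_\gamma\), there is a set \(\cA\subset\cM\) with \(\nu_{t_0}(\cA)\ge1-C_\gamma V^{-\gamma}\) on which the trajectory is defined for all \(t\ge t_0\) and
\begin{equation}\label{eq:rate}
 \lim_{t\to\infty}\frac{\ln|v(t)|}{\ln t}=1 .
\end{equation}
Consequently, the set of initial data in \(Q_0\times\{|v|\le V\}\) for which \eqref{eq:rate} fails has Lebesgue measure \(O(V^{2-\gamma})\).
\end{theorem}

\begin{theorem}[Limit laws]\label{thm:law}
Assume that \(b>0\) and put \(I(t)=\sqrt{|Q_t|}\,|v(t)|\).
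\begin{enumerate}
\item[(a)] As \(V\to\infty\), the process \(s\mapsto I(t_0+Vs)/V\) converges in law, for the topology of locally uniform convergence, to the solution of
\begin{equation}\label{eq:sde}
 dY=b\,ds+\sqrt{bY}\,dB_s,\qquad Y(0)=\sqrt{|Q_{t_0}|}.
\end{equation}
\item[(b)] Fix a large \(V\). Under \(\nu_{t_0}\) conditioned on \(\cA\), the variable \(I(t)/t\) converges in law, as \(t\to\infty\), to the density \(4b^{-2}ze^{-2z/b}\) on \((0,\infty)\).
\end{enumerate}
\end{theorem}

Here \(B_s\) is a Brownian motion, so that \(4Y/b\) is a squared Bessel process of dimension four. Both theorems are proved in Section \ref{sec:acc}. The condition \(b>0\) can be checked on a single periodic orbit.

\begin{proposition}\label{prop:positive}
Let \(\cL(t)\) be the length of a periodic orbit of \(T_t\) without tangencies, continued to nearby times. If \(\partial_t\bigl(\cL(t)/\sqrt{|Q_t|}\bigr)\neq0\) at some time, then \(b>0\). In particular, \(b>0\) unless the least distance between two scatterers is a constant multiple of \(\sqrt{|Q_t|}\). Hence \(b>0\) on a \(\cC^\infty\)-open and dense set of motions.
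\end{proposition}

The proof is in Section \ref{sec:example}. We close this section with a comment on the scope of the results. If all the scatterers are translated together, then \eqref{eq:A} is a coboundary and \(b=0\). We say nothing about such degenerate motions. We also say nothing about the dynamics at low speed, which is not a perturbation of a static billiard. Finally, the conjecture of \cite{LRA00} concerns all chaotic tables, while we treat the dispersing ones with finite horizon.

\section{Lipschitz estimates}\label{sec:Lip}

In this section we show that the mean gain after a short delay is a regular function of the initial state. On \(\cM\) we use the local coordinates
\[
 \xi=\alpha+\vf,\qquad\zeta=\alpha-\vf .
\]
A dot denotes a derivative with respect to \(\xi\). The constants \(\lambda<1\) and \(D_1,D_2,D_3\) below are fixed in Section \ref{ss:growth}.

\begin{definition}
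A standard curve \(W\) is a \(\cC^2\) graph \(\xi\mapsto(\zeta,t,\ve)\) over an interval, with \(|\vf|\le\pi/2\) and
\begin{equation}\label{eq:standard}
\begin{aligned}
 &|\dot\zeta|\le\lambda, &&|\dot t|\le D_1\ve, &&|\dot\ve|\le D_1\ve^2,\\
 &|\ddot\zeta|\le D_2(1+\dot\zeta), &&|\ddot t|\le D_3\ve, &&|\ddot\ve|\le D_3\ve^2 .
\end{aligned}
\end{equation}
A standard pair \((W,\psi)\) is the measure \(\psi\,d\xi\) on \(W\), where \(\psi:\bR\to\mathbb C\) has bounded variation and vanishes outside the interval of \(W\). A standard family \(\cG\) is a sum, or an integral, of standard pairs. Its mass \(|\cG|\) is the corresponding sum of the numbers \(\|\psi\|_{L^1}\), and \(\cZ(\cG)\) is the sum of the numbers \(\Var\psi\).
\end{definition}

We write \(\cG(B)\) for the integral of \(B\). Along a standard curve \(\dot\alpha,\dot\vf\ge c\) and \(|\dot I|\le C\). In particular the curves have bounded length and \(|\cG|\le C\cZ(\cG)\). Note that \(\sup|\psi|\le\Var\psi\), and that restricting \(\psi\) to an interval does not increase its variation. We call \emph{lines} the curves on which \(\zeta,t,\ve\) are constant. Disintegrated along lines, \(\nu_t\) is a family with \(\cZ\le C\).

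An \emph{observable of length} \(n\ge1\) is a bounded function \(B\) for which there is \(C_B\) with
\[
 |B(x)-B(\tilde x)|\le C_B\max_{k\le n}|x_k-\tilde x_k|
\]
whenever \(x\) and \(\tilde x\) have the same itinerary, that is, visit the same scatterers in the plane up to step \(n\). We let \(\|B\|\) be \(\sup|B|\) plus the best constant \(C_B\). By Section \ref{ss:flights}, \(A\) and \(\tau\) are observables of length one.

From now on \(J\) is a large number, to be thought of as the size of \(I\), and
\[
 L=\lceil\ln^2J\rceil .
\]
All the curves we consider satisfy \(\ve\le C/J\). A quantity is \emph{negligible} if it is smaller than every power of \(1/J\). The next three propositions hold for some \(\theta\in(0,1)\) and are proved in Section \ref{sec:coupling}.

\begin{proposition}[Growth]\label{prop:growth}
The image of a standard pair is a finite sum of standard pairs, positive if the original one is, and on each of them \(\cF^{-1}\) contracts \(\xi\) by a factor at most \(\lambda\). The resulting family \(\cF\cG\) satisfies
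\[
 |\cF\cG|=|\cG|,\qquad \cZ(\cF\cG)\le\theta\cZ(\cG)+C|\cG| .
\]
\end{proposition}

For \(h\in\bR^2\), let \(\cG+h\) be obtained by translating \(\cG\) by \(h\) in \((\alpha,\vf)\) and discarding what leaves \(\cM\). We say that \(\tilde\cG\) is \emph{\((\rho,\eta)\)-close} to \(\cG\) in either of two cases. In the first, \(\tilde\cG=\cG+h\) with \(|h|\le\rho\). In the second, each curve is replaced by a standard curve with the same interval and the same density, such that
\[
 \|\zeta-\tilde\zeta\|_{\cC^1}\le\rho,\qquad\|t-\tilde t\|_{\cC^1}+\|\ve-\tilde\ve\|_{\cC^1}\le\eta .
\]

\begin{proposition}[Coupling]\label{prop:coupling}
Let \(\tilde\cG\) be \((\rho,\eta)\)-close to \(\cG\), let \(1\le n\le\sqrt J\), and put \(d_k=\theta^k\rho+\rho/J+n\eta\). If \(\ve=0\) on all the curves, one may take \(J=\infty\). Then
\[
 \cG=\Pi_1+\sum_{k=0}^n\cF_*^{-k}\cD_k,\qquad \tilde\cG=\Pi_2+\sum_{k=0}^n\cF_*^{-k}\tilde\cD_k,
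\]
with the following properties.
\begin{enumerate}
\item[(a)] \(\Pi_1,\Pi_2\) are the marginals of a measure \(\Pi\) of total variation at most \(|\cG|\), which is positive if \(\cG\) is. It is carried by pairs \((x,\tilde x)\) that lie on corresponding curves, have the same itinerary, and satisfy \(|x_k-\tilde x_k|\le Cd_k\) for \(k\le n\).
\item[(b)] The defects \(\cD_k,\tilde\cD_k\) are standard families, with mass at most \(Cd_k\cZ(\cG)\) and with \(\cZ\) at most \(C\cZ(\cG)\).
\end{enumerate}
\end{proposition}

\begin{proposition}[Frozen tables]\label{prop:frozen}
Let \(\cG\) be a family on which \(\ve=0\) and \(t\) is constant. The following bounds are uniform in \(t\).
\begin{enumerate}
\item[(a)] For an observable \(B\) of any length,
\[
 |\cG(B\circ T_t^n)-\cG(1)\nu_t(B)|\le C\theta^n\|B\|\cZ(\cG).
\]
\item[(b)] Let \(\tau^{(m)}=\sum_{k<m}\tau_k\) and let \(g\) be Lipschitz on \(\cM\). If \(J^{-1}\le|\omega|\le J\) and \(L^2\max\{1,\omega^{-2}\}\le m\le J\), then
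\[
 \bigl|\cG\bigl(e^{i\omega\tau^{(m)}}g\circ T_t^m\bigr)\bigr|\le CJ^{-6}\|g\|\cZ(\cG).
\]
\end{enumerate}
\end{proposition}

If we bound the defects by their mass, Proposition \ref{prop:coupling} gives, for \(B\) of length \(n\),
\begin{equation}\label{eq:crude}
 |\cG(B)-\tilde\cG(B)|\le C\|B\|\cZ(\cG)\sum_{k\le n}d_k .
\end{equation}
To \emph{freeze} a family is to replace, on each curve, \(\ve\) by \(0\) and \(t\) by its value at the midpoint. The frozen family \(\cG^0\) is \((0,C/J)\)-close to \(\cG\). Hence
\begin{equation}\label{eq:freeze}
 |\cG(B)-\cG^0(B)|\le Cn^2J^{-1}\|B\|\cZ(\cG).
\end{equation}
In the same way, since the density of \(\nu_t\) is smooth in \(t\),
\begin{equation}\label{eq:lipt}
 |\nu_t(B)-\nu_{t'}(B)|\le Cn^2\|B\|\,|t-t'| .
\end{equation}
The image of \(A\nu_t\) under \(T_t\) is a family with \(\cZ\le C\). By Proposition \ref{prop:frozen}(a), the series for \(\sigma_t^2\) converges exponentially and uniformly in \(t\). Its sum is continuous by \eqref{eq:lipt}.

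\begin{lemma}\label{lem:zero}
Let \(B\) have length at most \(4L\), with \(\nu_t(B)=0\) for all \(t\). For \(2L\le n\le3L\),
\[
 |\cG(B\circ\cF^n)|\le C\|B\|\bigl(L^2J^{-1}|\cG|+\theta^L\cZ(\cG)\bigr).
\]
\end{lemma}
\begin{proof}
By Proposition \ref{prop:growth}, \(\cZ(\cF^L\cG)\le C|\cG|+\theta^L\cZ(\cG)\). Freeze \(\cF^L\cG\) using \eqref{eq:freeze}, and apply Proposition \ref{prop:frozen}(a) to each frozen curve for the remaining \(n-L\ge L\) steps.
\end{proof}

The next lemma is the key estimate. In its dependence on \(\rho\) it improves \eqref{eq:crude} by almost a factor \(1/J\), because the defects are themselves standard families.

\begin{lemma}\label{lem:gain}
If \(\tilde\cG\) is \((\rho,\eta)\)-close to \(\cG\) and \(\rho\le1\), then
\[
 |\cG(A\circ\cF^{3L})-\tilde\cG(A\circ\cF^{3L})|\le C\bigl(L^2(\rho/J+\eta)+L\theta^L\bigr)\cZ(\cG).
\]
\end{lemma}
\begin{proof}
Normalize \(\cZ(\cG)=1\) and apply Proposition \ref{prop:coupling} with \(n=3L+1\). The coupled part contributes at most \(Cd_{3L}\). The defects with \(k>L\) contribute at most
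\[
 C\sum_{L<k\le n}d_k\le C(\theta^L+L\rho/J+L^2\eta).
\]
For \(k\le L\), Lemma \ref{lem:zero} and \eqref{eq:zero} give
\[
 |\cD_k(A\circ\cF^{3L-k})|+|\tilde\cD_k(A\circ\cF^{3L-k})|\le C(L^2J^{-1}d_k+\theta^L).
\]
Since \(\sum_{k\le L}d_k\le C(\rho+L^2\eta)\), the claim follows.
\end{proof}

Let \(\|\cdot\|_J\) be the supremum norm plus the Lipschitz constant for the distance
\[
 d_J(x,\tilde x)=|y-\tilde y|+J|t-\tilde t|+J|\ve-\tilde\ve| .
\]
Fix a smooth even probability density \(\mathsf k\) supported in the unit disc, let \(\mathsf k_\rho(h)=\rho^{-2}\mathsf k(h/\rho)\), and put
\[
 \sS_\rho B(y,t,\ve)=\int B(y+h,t,\ve)\,\mathsf k_\rho(h)\,dh,
\]
where \(B\) is extended by zero outside \(\cM\). Then \(\cG(\sS_\rho B)\) is an average of the numbers \((\cG+h)(B)\), \(|h|\le\rho\).

\begin{lemma}\label{lem:Gamma}
Let \(\rho=J^{-1/20}\). There is a function \(\Gamma\) on \(\{\ve\le C/J\}\), \(1\)-periodic in \(t\), such that for every family \(\cG\)
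\[
 \|\Gamma\|_J\le\frac{CL^2}{\rho J},\qquad
 |\cG(A\circ\cF^{3L})-\cG(\Gamma)|\le\frac{CL^2\rho}{J}\,\cZ(\cG).
\]
\end{lemma}
\begin{proof}
By Lemma \ref{lem:gain}, \(\hat\Gamma=\sS_\rho(A\circ\cF^{3L})\) satisfies the second inequality. The value \(\hat\Gamma(x)\) is the integral of \(A\circ\cF^{3L}\) against a family of lines with mass at most one and \(\cZ\le C/\rho\). Thus \(|\hat\Gamma|\le CL^2/J\), by Lemma \ref{lem:zero}.

If only \(y\) is changed, the difference of the two families has mass at most \(C|y-\tilde y|/\rho\), and we use Lemma \ref{lem:zero} again. If only \((t,\ve)\) is changed, the two families are \((0,|t-\tilde t|+|\ve-\tilde\ve|)\)-close, and we use Lemma \ref{lem:gain}. Up to a negligible additive term, this gives \(|\hat\Gamma(x)-\hat\Gamma(\tilde x)|\le Kd_J(x,\tilde x)\) with \(K=CL^2/(\rho J)\). The function \(\Gamma(x)=\inf_{\tilde x}\{\hat\Gamma(\tilde x)+Kd_J(x,\tilde x)\}\) is \(K\)-Lipschitz and differs negligibly from \(\hat\Gamma\).
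\end{proof}

\section{Linear response}\label{sec:LR}

We now compute the mean and the variance of the change of \(I\) over many periods. For a standard pair \(\ell\), let \(I(\ell)\) and \(t(\ell)\) be the values at the midpoint of its curve.

If \(\ell\) is a probability measure, Proposition \ref{prop:growth} writes its image as a convex combination of standard pairs that are probability measures. This defines a Markov chain \((\ell_n)\). We realize it together with the orbit \((x_n)\), so that \(x_n\) has law \(\ell_n\) conditionally on \(\ell_0,\dots,\ell_n\). We have
\begin{equation}\label{eq:Zchain}
 \bE[\cZ(\ell_{n+1})\mid\ell_0,\dots,\ell_n]\le\theta\cZ(\ell_n)+C .
\end{equation}

Throughout this section \(I(\ell_0)=J\), \(\cZ(\ell_0)\le J^{10}\) and \(P=J^{1/10}\). Let \(N\) be the first \(n\) such that
\[
 t(\ell_n)-t(\ell_0)\ge P\qquad\text{or}\qquad|I(\ell_n)-J|\ge J^{3/4}.
\]
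Put \(\Theta=t(\ell_N)-t(\ell_0)\) and \(\Delta=I(\ell_N)-J\). Since \(A\) is bounded and \(c\le\tau\le C\),
\begin{equation}\label{eq:apriori}
 cJ^{3/4}\le N\le CPJ,\qquad cJ^{-1/4}\le\Theta\le2P,\qquad|\Delta|\le2J^{3/4}.
\end{equation}

\begin{proposition}\label{prop:block}
For \(J\) large we have \(\bE\Theta\ge P/2\) and \(\bP\bigl(\cZ(\ell_N)>I(\ell_N)^{10}\bigr)\le J^{-8}\). Moreover,
\[
 \bE\Delta=\bigl(b+O(J^{-1/30})\bigr)\bE\Theta,\qquad
 \bE\Delta^2=\bigl(b+O(J^{-1/30})\bigr)J\,\bE\Theta .
\]
\end{proposition}

The proof needs three lemmas. First note that, by \eqref{eq:Zchain},
\begin{equation}\label{eq:Zbound}
 \bE[\cZ(\ell_n)\mathbf 1_{n\le N}]\le\theta^nJ^{10}+C .
\end{equation}

\begin{lemma}\label{lem:sum}
Let \(B\) be bounded and \(0\le m\le\sqrt J\). Suppose that \(|\ell(B\circ\cF^m)|\le\delta\cZ(\ell)\) for every probability pair \(\ell\) with \(|I(\ell)-J|\le J^{3/4}\). Then
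\[
 \Bigl|\bE\sum_{n<N}B(x_n)\Bigr|\le C(m+L)\sup|B|+CPJ\delta .
\]
\end{lemma}
\begin{proof}
At the price of the first term on the right, we may replace the sum by \(\sum_{L\le n<N}B(x_{n+m})\). Condition the \(n\)-th term on \(\ell_0,\dots,\ell_n\), and use \eqref{eq:Zbound} and \eqref{eq:apriori}.
\end{proof}

For a function \(G\) that is \(1\)-periodic in \(t\), define its average per unit time by
\[
 \langle G\rangle(I)=\int_0^1\frac{w(t)}{\bar\tau_t}\int_\cM G\bigl(y,t,1/w(t)\bigr)\,d\nu_t(y)\,dt,\qquad w(t)=\frac I{\sqrt{|Q_t|}} .
\]
A bound on \(\|G\|_J\) allows \(G\) to oscillate in \(t\) on the scale of a single flight. For this reason the next lemma needs Proposition \ref{prop:frozen}(b).

\begin{lemma}[Averaging]\label{lem:avg}
We have
\[
 \bE\sum_{n<N}G(x_n)=\langle G\rangle(J)\,\bE\Theta+O\bigl(JL^2\|G\|_J\bigr).
\]
\end{lemma}
\begin{proof}
Let \(\|G\|_J=1\) and \(w(t)=J/\sqrt{|Q_t|}\). For \(n<N\) we have \(J|\ve_n-1/w(t_n)|\le CJ^{-1/4}\). Up to a total error \(O(J)\) we may therefore replace \(G\) by \(G(y,t,1/w(t))\). So we assume that \(G=G(y,t)\), with Lipschitz constants \(C\) in \(y\) and \(CJ\) in \(t\).

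Let \(\chi\) be a Schwartz function whose Fourier transform equals \(1\) on \([-1,1]\) and vanishes outside \([-2,2]\). Put \(G^{[r]}(y,t)=\int G(y,t-rs)\chi(s)\,ds\), and split
\[
 G=G^{\rm hi}+G^{\rm mid}+G^{\rm lo},\qquad G^{\rm hi}=G-G^{[1/(PJ)]},\qquad G^{\rm lo}=G^{[P/J]} .
\]
Since \(|G^{\rm hi}|\le C/P\), this part contributes \(O(J)\).

\emph{Middle frequencies.} We have \(G^{\rm mid}=\sum_jg_j(y)e^{2\pi ijt}\), where \(\|g_j\|\le C\) and \(J/P\le2\pi|j|\le2PJ\). Let \(m=\lceil L^3P^2\rceil\), and let \(\ell\) be as in Lemma \ref{lem:sum}. Let \(\bar\ve\asymp1/J\) be the value of \(\ve\) at the midpoint of its curve \(W\). Along \(W\) the time is a \(C/J\)-Lipschitz function \(t_W\) of \(\vf\), which we extend to all \(\vf\). On \(W\),
\[
 t_m=t_W(\vf)+\bar\ve\,\tau^{(m)}+O(m^2J^{-2}).
\]
Hence \(G^{\rm mid}\circ\cF^m\) differs on \(W\) by \(O(m^2/J)\) from \(B=G^{\rm mid}(y_m,t_W(\vf)+\bar\ve\tau^{(m)})\). This is an observable of length \(m\) with \(\|B\|\le Cm\). By \eqref{eq:freeze}, freezing \(\ell\) changes \(\ell(B)\) by at most \(Cm^3\cZ(\ell)/J\).

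On the frozen curve we treat each \(j\) separately. We absorb \(e^{2\pi ijt_W}\) into the density, which multiplies \(\cZ\) by at most \(CP\). Then we apply Proposition \ref{prop:frozen}(b) with \(\omega=2\pi j\bar\ve\), which satisfies \(c/P\le|\omega|\le CP\). The sum over \(j\) is at most \(CP^2J^{-5}\cZ(\ell)\). By Lemma \ref{lem:sum}, the contribution of \(G^{\rm mid}\) is \(O(Pm^3)=O(J)\).

\emph{Low frequencies.} Let \(\bar G(t)=\nu_t(G^{\rm lo})/\bar\tau_t\). The observable \(G^{\rm lo}-\tau\bar G\) has zero mean for every \(\nu_t\), and its norm is at most \(CJ/P\). By Lemmas \ref{lem:zero} and \ref{lem:sum} it contributes \(O(JL^2)\). Finally,
\[
 \tau_n\bar G(t_n)=(t_{n+1}-t_n)w_n\bar G(t_n)=\int_{t_n}^{t_{n+1}}w(t)\bar G(t)\,dt+O(1/P).
\]
By periodicity, the sum of these terms over \(n<N\) is \(\Theta\int_0^1w\bar G\,dt+O(J)\). The last integral is \(\langle G^{\rm lo}\rangle(J)\). Moving the convolution onto the smooth weight in the definition of \(\langle\cdot\rangle\) shows that it equals \(\langle G\rangle(J)+O(P)\).
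\end{proof}

Let \(S_n=I_n-I_0=\sum_{k<n}A_k\), and define
\[
 \Upsilon=S_{3L+1}^2-S_{3L}^2=A_{3L}^2+2A_{3L}\sum_{k<3L}A_k .
\]
This is an observable of length \(3L+1\) with \(\|\Upsilon\|\le CL\). By invariance of \(\nu_t\), the difference \(\nu_t(\Upsilon)-\sigma_t^2\) is negligible.

\begin{lemma}\label{lem:liouville}
The function of Lemma \ref{lem:Gamma} satisfies \(\langle\Gamma\rangle(J)=b+O(L^2J^{-1/20})\).
\end{lemma}
\begin{proof}
Let \(\phi\) be a smooth function of \(I\), compactly supported in the region of large speeds, and let \(\Psi\) be a primitive of \(\phi\). The number
\[
 \int\bigl(\Psi(I_1)-\Psi(I_0)\bigr)d\mu
\]
is linear in \(\phi\). If \(\int\phi=0\) it vanishes, because then \(\Psi\) can be taken with compact support and \(\mu\) is invariant. Thus it is a fixed multiple of \(\int\phi\).

Now take \(\phi(I)=\phi_*((I-J)/J^{3/4})\), where \(\phi_*\) is a smooth probability density supported in \([-1,1]\). The integrands below vanish outside a set of \(\mu\)-measure \(O(J^{11/4})\). By Taylor's formula,
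\[
 \Psi(I_{3L+1})-\Psi(I_{3L})=\phi(I)A_{3L}+\tfrac12\phi'(I)\Upsilon+O(L^2J^{-3/2}).
\]
By invariance and the previous paragraph, the left side has integral \(O(J^{3/4})\). Therefore
\[
 \int\phi(I)A_{3L}\,d\mu=-\frac12\int\phi'(I)\Upsilon\,d\mu+O(L^2J^{5/4}).
\]
The measures \(\phi(I)\mu\) and \(\phi'(I)\mu\) are families of lines, with \(\cZ=O(J^{11/4})\) and \(\cZ=O(J^2)\) respectively. By \eqref{eq:freeze} and \eqref{eq:mu},
\[
 \int\phi'(I)\Upsilon\,d\mu=2\pi b\int\phi'(I)I^2dI+O(L^3J)=-4\pi b\int\phi(I)I\,dI+O(L^3J).
\]
By Lemma \ref{lem:Gamma} and \eqref{eq:mu}, with \(\rho=J^{-1/20}\),
\[
 \int\phi(I)A_{3L}\,d\mu=2\pi\int\langle\Gamma\rangle(I)\phi(I)I\,dI+O(L^2\rho J^{7/4}).
\]
On the support of \(\phi\), the bound on \(\|\Gamma\|_J\) gives \(|\langle\Gamma\rangle(I)-\langle\Gamma\rangle(J)|\le CL^2\rho^{-1}J^{-1/4}\). It remains to divide by \(2\pi\int\phi(I)I\,dI\asymp J^{7/4}\).
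\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:block}}]
By \eqref{eq:Zbound} and \eqref{eq:apriori}, \(\bE\cZ(\ell_N)\le CPJ\). Markov's inequality gives the bound on \(\cZ(\ell_N)\).

Next, \(\Delta=\sum_{n<N}A(x_{n+3L})+O(L)\). We apply Lemma \ref{lem:sum} to \(A\circ\cF^{3L}-\Gamma\), with \(m=0\), and Lemma \ref{lem:avg} to \(\Gamma\). With Lemmas \ref{lem:Gamma} and \ref{lem:liouville} this yields
\begin{equation}\label{eq:mean}
 \bE\Delta=\langle\Gamma\rangle(J)\bE\Theta+O(L+PL^2\rho+L^4/\rho)=b\,\bE\Theta+O(L^4J^{1/20}).
\end{equation}

For the second moment we use the identity
\[
 S_{N+3L}^2-S_{3L}^2=\sum_{n<N}\bigl(\Upsilon(x_n)+2S_nA(x_{n+3L})\bigr).
\]
Its left side is \(\Delta^2+O(LJ^{3/4})\). Given \(\ell_0,\dots,\ell_n\) with \(n<N\), the function \(S_n\) is \(C\)-Lipschitz along the curve of \(\ell_n\) and bounded by \(CJ^{3/4}\). We absorb it into the density and use Lemma \ref{lem:zero} and \eqref{eq:Zbound}. In total, the terms \(S_nA(x_{n+3L})\) contribute \(O(PJ^{3/4}L^2)\).

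Let \(\bar\Upsilon(t)=\nu_t(\Upsilon)\). By \eqref{eq:lipt} we have \(\|\Upsilon-\bar\Upsilon\|\le CL^3\) and \(\|\bar\Upsilon\|_J\le C\). By Lemmas \ref{lem:zero} and \ref{lem:sum}, replacing \(\Upsilon\) by \(\bar\Upsilon\) costs \(O(PL^5)\). Lemma \ref{lem:avg} then gives
\begin{equation}\label{eq:var}
 \bE\Delta^2=bJ\,\bE\Theta+O(JL^2).
\end{equation}
In particular \(\bP(|\Delta|\ge J^{3/4})\le CPJ^{-1/2}\). Outside this event \(\Theta\ge P\), so that \(\bE\Theta\ge P/2\). The statement now follows from \eqref{eq:mean} and \eqref{eq:var}.
\end{proof}

\section{Fermi acceleration}\label{sec:acc}

In this section we prove Theorems \ref{thm:acc} and \ref{thm:law} by iterating Proposition \ref{prop:block}. Fix \(\gamma\in(0,1)\) and a large threshold \(J_*\) depending on \(\gamma\). Call a probability pair \emph{alive} if \(I(\ell)\ge J_*\) and \(\cZ(\ell)\le I(\ell)^{10}\).

The initial measure is an average of lines \(\ell^{(0)}\), which are alive if \(V\) is large. If \(\ell^{(j)}\) is alive, we run the chain of Section \ref{sec:LR} from it and let \(\ell^{(j+1)}\) be the pair reached at the stopping time \(N\). We stop at the first pair that is not alive, and call this event \emph{death}. Put
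\[
 J_j=I(\ell^{(j)}),\qquad s_j=t(\ell^{(j)})-t_0,\qquad\bar\Theta_j=\bE[s_{j+1}-s_j\mid\cH_j],
\]
where \(\cH_j\) is the history of the chain up to \(\ell^{(j)}\). During the \(j\)-th block,
\begin{equation}\label{eq:inblock}
 |I(t)-J_j|\le CJ_j^{3/4}.
\end{equation}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:acc}}]
If \(\ell^{(j)}\) is alive, Taylor's formula, \eqref{eq:apriori} and Proposition \ref{prop:block} give
\[
 \bE[J_{j+1}^{-\gamma}-J_j^{-\gamma}\mid\cH_j]
 =\Bigl(-\frac{b\gamma(1-\gamma)}2+O(J_j^{-1/30})\Bigr)J_j^{-1-\gamma}\bar\Theta_j .
\]
Let \(Z_j=J_j^{-\gamma}\) before death, and \(Z_j=J_*^{-\gamma}\) from death on. Death through \(J_{j+1}<J_*\) makes \(Z_{j+1}\) smaller than \(J_{j+1}^{-\gamma}\), and death through \(\cZ\) has probability at most \(J_j^{-8}\). Hence, for \(J_*\) large, \((Z_j)\) is a positive supermartingale, whose drift before death is at most \(-c_\gamma J_j^{-1-\gamma}\). There are three consequences.
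\begin{enumerate}
\item[(i)] Death has probability at most \((J_*/J_0)^\gamma\).
\item[(ii)] From an alive pair with \(I(\ell)=J\), the probability of ever reaching an alive pair with \(I(\ell)\le J'\) is at most \((J'/J)^\gamma\).
\item[(iii)] Almost surely on survival, \(\sum_jJ_j^{-1-\gamma}<\infty\), and so \(J_j\to\infty\).
\end{enumerate}
On survival we also have \(s_j\to\infty\), since \eqref{eq:apriori} gives \(J_j=O(j^4)\) and \(s_{j+1}-s_j\ge cJ_j^{-1/4}\).

We turn to the rate. Stopped at death, \(J_j-bs_j/2\) is a submartingale and \(J_j-2bs_j\) is a supermartingale. Let \(E_k\) be the first time \(s_j\) at which \(J_j\ge2^k\) or death occurs, and let \(\delta>0\) be small. Optional stopping of the submartingale gives \(\bE E_k\le C2^k\). Stopping the supermartingale at \(E_k\), or as soon as \(s_j>2^{(1-\delta)k}\), shows that for large \(k\) the level \(2^k\) is reached before time \(2^{(1-\delta)k}\) with probability at most \(C2^{-\delta k}\).

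By (ii) and the Borel--Cantelli lemma, almost surely on survival and for all large \(k\),
\[
 2^{(1-\delta)k}\le E_k\le2^{(1+\delta)k},\qquad J_j\ge2^{(1-\delta)k}\ \text{ whenever }s_j\ge E_k .
\]
Since \(\delta\) is arbitrary, this and \eqref{eq:inblock} give \eqref{eq:rate}. Let \(\cA\) be the set of \(y\) for which the conditional probability of survival is positive, with a null set removed. By (i) it has the required measure.

For the last statement, consider initial data at time zero with large speed. Their first collision occurs at a time in \([0,C/w]\). The map to the first collision is injective and, by Liouville's theorem, carries Lebesgue measure to a restriction of \(\mu\). By \eqref{eq:mu} and the uniformity in \(t_0\), the exceptional set has measure at most a constant times \(1+\int_1^{V+C}w^{1-\gamma}dw\).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:law}}]
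After death, continue the chain artificially by \(s_{j+1}=s_j+1\) and \(J_{j+1}=J_j+b\pm\sqrt{b|J_j|}\), with independent fair signs. Let \(\hat s_j=\sum_{i<j}\bar\Theta_i\), and define
\[
 Y^M(s)=J_j/M\qquad\text{for }\hat s_j\le Ms<\hat s_{j+1}.
\]
We let \(M\to\infty\), with \(M=V\) in (a) and with \(V\) fixed in (b).

As long as \(s\) and \(Y^M\) are bounded, the jumps of \(Y^M\) are \(O(M^{-1/4})\). By Proposition \ref{prop:block}, its compensator and its predictable quadratic variation differ from \(bs\) and \(b\int_0^s|Y^M|\) by
\[
 O\Bigl(M^{-1}\sum\bar\Theta_jJ_j^{-1/30}\Bigr)+o(1),
\]
where the sum is over the alive indices with \(\hat s_j\le Ms\). This tends to zero in probability, by (ii) in case (a) and by (iii) in case (b).

The equation \(dY=b\,ds+\sqrt{b|Y|}\,dB_s\) is well posed by the Yamada--Watanabe theorem, and its solution stays nonnegative. The diffusion approximation theorem \cite[Theorem 7.4.1]{EK86} states that vanishing jumps, convergence of these two characteristics up to the exit times from bounded sets, and well posedness imply convergence in law. So \(Y^M\) converges to \(Y\), with \(Y(0)=\sqrt{|Q_{t_0}|}\) in case (a) and \(Y(0)=0\) in case (b).

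The martingale \(s_j-\hat s_j\), stopped at the same exit times, has variance \(O(M^{11/10})\). We may therefore replace \(\hat s_j\) by \(s_j\). Together with (i) and \eqref{eq:inblock}, this proves (a).

In case (b), \(4Y(1)/b\) is a chi-square variable with four degrees of freedom, which gives the stated density. Restarting from the \(j\)-th block, we obtain the same limit conditionally on any event of \(\cH_j\). By approximation in \(L^1\), the limit also holds under any probability density that is measurable for \(\bigvee_j\cH_j\). On survival \(y\) is measurable for this \(\sigma\)-algebra, since the inverse branches contract. We may thus use the density proportional to \(\mathbf 1_{\rm survival}/\bP({\rm survival}\mid y)\). Under it, \(y\) has law \(\nu_{t_0}(\cdot\mid\cA)\).
\end{proof}

\section{A pulsating Lorentz gas}\label{sec:example}

We first prove the criterion for \(b>0\), by a Liv\v sic type argument, and then apply it to the example of the introduction.

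\begin{lemma}\label{lem:tight}
Fix \(t\). Let \(B\) be an observable of length one with \(B=f\circ T_t-f\) almost everywhere, where \(f\in L^2(\nu_t)\). For every \(Z\), the laws of \(f\) under the probability families \(\cG\ll\nu_t\) with \(\cZ(\cG)\le Z\) form a tight set.
\end{lemma}
\begin{proof}
Let \(B^{(n)}=f\circ T_t^n-f\) be the Birkhoff sums. By Proposition \ref{prop:coupling}, for \(|h|\le\rho\) the families \(\cG\) and \(\cG+h\) can be coupled, up to a mass \(C\rho Z\), so that the values of \(B^{(n)}\) differ by at most \(C\rho\|B\|\). The average of \(\cG+h\) against \(\mathsf k_\rho\) has Lebesgue density at most \(C\rho^{-2}\), and \(B^{(n)}\) is bounded in \(L^2(\nu_t)\). Since \(\rho\) is arbitrary, the laws of \(B^{(n)}\) under \(\cG\) are tight, uniformly in \(n\) and \(\cG\). By mixing, the law of \(f\circ T_t^n\) under \(\cG\) tends to the law of \(f\) under \(\nu_t\). The claim follows from \(f=f\circ T_t^n-B^{(n)}\).
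\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:positive}}]
Suppose that \(b=0\), so that \(\sigma_t^2=0\) for all \(t\). Fix \(t\). As correlations decay exponentially, the Birkhoff sums of \(A\) are bounded in \(L^2(\nu_t)\). A weak limit of their Ces\`aro means gives \(A=f\circ T_t-f\) with \(f\in L^2(\nu_t)\).

Consider a periodic point \((\xi_*,\zeta_*)\) of period \(m\) without tangencies, and let \(\Sigma\) be the sum of \(A\) over one period. For a small fixed \(r\), let \(U_k\) be the set of points that follow this orbit for \(km\) collisions, with \(|\zeta_0-\zeta_*|\le r\) and \(|\xi_{km}-\xi_*|\le r\). By hyperbolicity, their distance from the orbit at step \(j\) is at most \(C(\theta^j+\theta^{km-j})r\). Hence
\begin{equation}\label{eq:livsic}
 f\circ T_t^{km}-f=k\Sigma+O(1)\quad\text{on }U_k .
\end{equation}
Each line of \(U_k\) is mapped onto a standard curve over \([\xi_*-r,\xi_*+r]\). The distortion is bounded, because the map is smooth near the orbit. So the normalized restriction of \(\nu_t\) to \(T_t^{km}U_k\) is a family with \(\cZ\) bounded in \(k\). By Lemma \ref{lem:tight}, \(f\) is tight on the sets \(T_t^{km}U_k\).

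The involution \(\vf\mapsto-\vf\) exchanges \(\xi\) with \(\zeta\) and conjugates \(T_t\) to its inverse. The same argument therefore shows that \(f\) is tight on the sets \(U_k\). By \eqref{eq:livsic}, \(\Sigma=0\). On the other hand, the first variation of length gives \(\cL'=-2\sum u\cos\vf\), so that by \eqref{eq:A}
\[
 \Sigma=-|Q_t|\,\partial_t\bigl(\cL/\sqrt{|Q_t|}\bigr).
\]
This proves the first statement.

The least distance \(d(t)\) between two scatterers is a minimum of finitely many smooth functions. A segment realizing it is an orbit of period two, and by minimality it touches no third scatterer. So \(b=0\) implies that \(d(t)^2/|Q_t|\) is constant.

Nonconstancy of this ratio is an open condition. To see that it is dense, add a small number \(s\) to all the support functions. If there are \(n\) scatterers per cell, the ratio becomes
\begin{equation}\label{eq:steiner}
 \frac{(d-2s)^2}{|Q|-s|\partial Q|-n\pi s^2}.
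\end{equation}
This is not constant on any interval of small \(s\), because the leading coefficients of numerator and denominator have opposite signs. Hence an arbitrarily small periodic function \(s(t)\) makes the ratio nonconstant.
\end{proof}

Now consider the discs of the introduction. Assumption (H1) is clear. Assumption (H2) holds because \(0.82<1\) and \(0.62<1/\sqrt2\). The large discs have radius greater than \(\sqrt2/4\), so they meet every line that is not parallel to an axis. The remaining lines are blocked because the sum of the two radii exceeds \(1/2\). This gives (H3). Finally, \(s(t)\) covers an interval, so \(b>0\) by \eqref{eq:steiner}. Theorems \ref{thm:acc} and \ref{thm:law} therefore apply.

\section{Coupling}\label{sec:coupling}

This section proves Propositions \ref{prop:growth}, \ref{prop:coupling} and \ref{prop:frozen}, in this order. It uses none of the lemmas above.

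\subsection{One flight}\label{ss:flights}
\textit{We write the collision map in an implicit form that is smooth up to tangencies.}

After the collision \(x\), the particle is at \(X+s(e(\xi)+\ve ue(\alpha))\) at time \(t+\ve s\). By (H2), (H3) and compactness, for small \(\ve\) it reaches another scatterer at some \(s=\tau\in[\tau_{\min},\tau_{\max}]\), with \(\tau_{\min}>0\). Only a bounded number of scatterers can be reached.

For such a scatterer \(O_a\), let \(\mathsf d(s)\) be the signed distance from \(O_a(t+\ve s)\) to the freely moving particle, for \(s\) in a fixed long interval. If \(\ve=0\), then \(\mathsf d\) is convex, and \(\mathsf d''\ge c\) wherever \(|\mathsf d|,|\mathsf d'|\le c\). The latter property persists for small \(\ve\). It follows that the ray does not return to the scatterer it leaves, and enters each other scatterer at most once.

For these other scatterers put \(g_a(x)=\min_s\mathsf d(s)\). This function is Lipschitz, and it is smooth where it is small. The ray meets \(O_a\) exactly when \(g_a\le0\). In that case the entry point is continuous in \(x\), and the entry angle satisfies
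\begin{equation}\label{eq:angle}
 \cos\vf_1\asymp\sqrt{|g_a|}.
\end{equation}
Let \(p=R\cos\vf\). Where \(|g_a|\le c\), differentiation along a standard curve at the minimum point \(s\) gives
\begin{equation}\label{eq:trans}
 |\dot g_a|=s+p\dot\alpha+O(\ve)\ge c .
\end{equation}

A flight from \(x\) to \(x_1\) is a solution of
\begin{equation}\label{eq:flight}
\begin{aligned}
 X_{a_1}(\alpha_1,t+\ve\tau)-X_a(\alpha,t)&=\tau\bigl(e(\xi)+\ve ue(\alpha)\bigr),\\
 -(w_1/w)\,e(\zeta_1)&=e(\xi)+\ve\bigl(ue(\alpha)-u_1e(\alpha_1)\bigr).
\end{aligned}
\end{equation}
The second equation says that \(w_1=w+\beta\) and \(\zeta_1=\xi+\pi+\ve\beta'\), where \(\beta,\beta'\) are smooth and \(\beta=u\cos\vf+u_1\cos\vf_1\) at \(\ve=0\).

Differentiate the first equation at \(\ve=0\), with \(t\) fixed. Its components along \(e'(\xi)\) and \(e(\xi)\) give
\begin{gather}
 (2\tau+p+p_1)\,d\xi=-p\,d\zeta-p_1\,d\xi_1,\label{eq:cross}\\
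 d\tau=R_1\sin\vf_1\,d\alpha_1-R\sin\vf\,d\alpha .\label{eq:contact}
\end{gather}
The coefficient on the left of \eqref{eq:cross} is at least \(2\tau_{\min}\), also at tangencies. By the implicit function theorem and compactness, \(\xi,\zeta_1,\tau,\beta,\beta'\) are therefore smooth functions of \((\zeta,\xi_1,t,\ve)\). This holds with uniform bounds, in a neighborhood of uniform size of any flight. Moreover,
\begin{equation}\label{eq:slow}
 \zeta_1=\xi+\pi+\ve\beta',\qquad t_1=t+\ve\tau,\qquad\ve_1=\ve/(1+\ve\beta).
\end{equation}
In particular
\[
 A=\sqrt{|Q_{t+\ve\tau}|}\,\beta+\bigl(\sqrt{|Q_{t+\ve\tau}|}-\sqrt{|Q_t|}\bigr)/\ve
\]
is smooth in the same variables, and is given by \eqref{eq:A} at \(\ve=0\).

\subsection{Growth of standard families}\label{ss:growth}
\textit{We show that standard curves are preserved and that variations contract.}

Insert the graph of a standard curve in the relation for \(\xi\) found above. By \eqref{eq:cross} we can solve it for \(\xi=H(\xi_1)\). The forward map is continuous on each branch and has the local left inverse \(H\), so it is monotone. Let \(\varkappa\) be the derivative of \(H(\xi_1)\) with respect to a constant shift of the function \(\zeta(\cdot)\). Up to errors \(O(\ve)\),
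\begin{equation}\label{eq:H}
 \dot\zeta_1=H'=\frac{-p_1}{2\tau+p_1+p(1+\dot\zeta)},\qquad
 \varkappa=\frac{-p}{2\tau+p_1+p(1+\dot\zeta)} .
\end{equation}
Here and below, dots on the image refer to \(\xi_1\). Let \(\lambda_0=R_{\max}/(R_{\max}+\tau_{\min})\) and fix \(\lambda\in(\lambda_0,1)\). Again up to errors \(O(\ve)\),
\begin{equation}\label{eq:contract}
 |H'|\le\lambda_0,\qquad
 |\varkappa|\frac{1+\dot\zeta}{1+\dot\zeta_1}=\frac{p(1+\dot\zeta)}{2\tau+p(1+\dot\zeta)}\le\lambda_0 .
\end{equation}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:growth}}]
Differentiating \eqref{eq:slow} and the equation for \(H\), we get
\[
 \dot t_1=H'\dot t+O(\ve),\qquad\dot\ve_1=H'\dot\ve+O(\ve^2),\qquad\ddot\zeta_1=\varkappa H'^2\ddot\zeta+O(1).
\]
The implied constants do not depend on \(D_1,D_2,D_3\) once \(\ve\) is small. Moreover,
\[
 H''=O(1),\qquad\ddot t_1=H'^2\ddot t+O(\ve),\qquad\ddot\ve_1=H'^2\ddot\ve+O(\ve^2),
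\]
with constants that depend only on \(D_1,D_2\). Choose \(D_1,D_2\) large, then \(D_3\) large, then \(\ve_*\) small. By \eqref{eq:contract}, the bounds \eqref{eq:standard} are preserved and \(|H'|\le\lambda\).

Let \(\delta_0\) be small. First split the density by a smooth partition of unity \((\chi_i)\) whose supports have length at most \(\delta_0\). We have
\[
 \sum_i\Var(\chi_i\psi)\le\Var\psi+C\delta_0^{-1}\|\psi\|_{L^1}.
\]
So it suffices to show that the variation contracts on a curve whose interval has length at most \(\delta_0\).

On such a curve, by \eqref{eq:trans}, each \(g_a\) either has constant sign or is monotone with one zero. In the second case \(|g_a|\le C\delta_0\). By (H2), the scatterers that are met, or almost met, come in the same order along all the rays. Hence the points that hit a given scatterer first form an interval, and there are at most \(C\) branches.

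Among the scatterers with \(g_a<0\) on the whole curve, only the first can be hit. On all the other branches \(|H'|\le C(\sqrt{\delta_0}+\ve)\), by \eqref{eq:angle} and \eqref{eq:H}. On a branch with image interval \(E\), the new density is \(\psi_1=(\psi\circ H)|H'|\mathbf 1_E\), and
\[
 \Var\psi_1\le\bigl(\sup|H'|+C|E|\bigr)\Var\psi .
\]
The length \(|E|\) tends to zero with \(\delta_0\), by uniform continuity of the entry point. For \(\delta_0\) and \(\ve_*\) small, the sum of these factors over the branches is at most some \(\theta<1\).
\end{proof}

\subsection{Iteration of two close families}
\textit{We match the images of two curves at equal values of \(\xi\), and collect what is left over.}

Consider two standard curves over the same interval. Write \(\delta\zeta,\delta t,\delta\ve\) for the differences of their graphs. For a small fixed \(c_1>0\), put
\[
 d^\zeta=\sup\frac{|\delta\zeta|}{1+\dot\zeta}+c_1\sup\frac{|\delta\dot\zeta|}{1+\dot\zeta},\qquad
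 d^t=\|\delta t\|_{\cC^1},\qquad d^\ve=\|\delta\ve\|_{\cC^1},
\]
and \(d=d^\zeta+d^t+d^\ve\). The weight \(1+\dot\zeta\) is taken on the first curve.

\begin{lemma}\label{lem:onestep}
Suppose that the interval has length at most \(\delta_0\), that \(d\) is small, and that both curves carry the density \(\psi\). For a given target scatterer let \(E,\tilde E\) be the image intervals, possibly empty, and \(\psi_1,\tilde\psi_1\) the image densities. Then
\begin{equation}\label{eq:L1}
 \|\psi_1-\tilde\psi_1\|_{L^1}\le Cd\Var\psi .
\end{equation}
Over \(E\cap\tilde E\) the two images satisfy
\begin{equation}\label{eq:rec}
\begin{gathered}
 d_1^\zeta\le\theta d^\zeta+C(d^t+d^\ve),\qquad d^t_1\le d^t+Cd^\ve+Cd/J,\\
 d_1^\ve\le(1+C/J)d^\ve+Cd/J^2 .
\end{gathered}
\end{equation}
\end{lemma}
\begin{proof}
All these flights lie in one neighborhood where the implicit form is valid. By the \(\cC^2\) bounds in \eqref{eq:standard}, we have \(\|H-\tilde H\|_{\cC^1}\le Cd\) on \(E\cap\tilde E\). Linearizing the equations for \(H\) and \(H'\) gives
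\begin{align*}
 \delta\zeta_1&=\varkappa\,\delta\zeta\circ H+O(d^t+d^\ve+d/J+d^2),\\
 \delta\dot\zeta_1&=\varkappa H'\,\delta\dot\zeta\circ H+O(\sup|\delta\zeta|+d^t+d^\ve+d/J+d^2).
\end{align*}
Choose \(c_1\) small, and then \(d\) and \(1/J\) small. The first inequality in \eqref{eq:rec} follows from \eqref{eq:contract}. The other two follow by subtracting the equations \eqref{eq:slow} and their derivatives. Indeed, by \eqref{eq:standard}, replacing \(\tilde H\) by \(H\) changes \(\tilde t\circ\tilde H\) by \(O(d/J)\) and \(\tilde\ve\circ\tilde H\) by \(O(d/J^2)\) in \(\cC^1\).

The integral of \(|\psi_1-\tilde\psi_1|\) over \(E\cap\tilde E\) is at most
\[
 Cd\sup|\psi|+\int\operatorname{osc}\bigl(\psi,[\xi-Cd,\xi+Cd]\bigr)d\xi\le Cd\Var\psi .
\]
It remains to bound the mass outside \(E\cap\tilde E\). Let \(C_1\) be large. Discard the points of the first curve that are within \(C_1d\) of an endpoint, or at which \(|g_a|\le C_1d\) for some \(a\). By \eqref{eq:trans} they have measure \(O(d)\).

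Take a remaining point, with image coordinate \(\xi_1\in E\). The implicit function theorem gives a solution of \eqref{eq:flight} that starts on the second curve, has the same \(\xi_1\), and is at distance \(O(d)\). For \(C_1\) large, all the \(g_a\) have the same signs at the two starting points, so the target is the same. By \eqref{eq:angle} we have \(\cos\vf_1\ge c\sqrt d\), hence \(|\tilde\vf_1|<\pi/2\). The new solution is thus the true flight, and \(\xi_1\in\tilde E\). Therefore the mass of \(\psi_1\) outside \(\tilde E\) is at most \(Cd\sup|\psi|\). Exchanging the two curves completes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:coupling}}]
If \(d_0\) is not small, take \(\cD_0=\cG\), \(\tilde\cD_0=\tilde\cG\) and \(\Pi=0\). So assume that \(d_0\) is small.

If \(\tilde\cG=\cG+h\), restrict each curve and its translate to their common interval, and give both the original density. Since \(\dot\vf\ge c\), the remainders form families \(\cD_0,\tilde\cD_0\) as in (b). By \eqref{eq:standard}, the paired curves have \(d^\zeta\le C\rho\), \(d^t\le C\rho/J\) and \(d^\ve\le C\rho/J^2\). In the other case the curves are already paired.

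Now iterate the following step. Split the common density by the partition of unity, and apply \(\cF\) to both curves. For each target, keep the two image curves over \(E\cap\tilde E\), both with the density \(\psi_1\mathbf 1_{E\cap\tilde E}\). Put \(\psi_1\mathbf 1_{E\setminus\tilde E}\) in the next defect of \(\cG\), and \(\tilde\psi_1-\psi_1\mathbf 1_{E\cap\tilde E}\) in the next defect of \(\tilde\cG\).

The densities that we keep are restrictions to intervals of those produced by Proposition \ref{prop:growth}. So the sum of their variations stays below \(C\cZ(\cG)\), and the same bound holds for each defect.

To control the distances, put \(d^s=d^t+nd^\ve\). Since \(n\le J\), \eqref{eq:rec} gives
\[
 d_1^\zeta\le\theta d^\zeta+Cd^s,\qquad d_1^s\le(1+C/n)d^s+Cd^\zeta/J .
\]
For a large constant \(C_2\), the quantity \(d^s+C_2d^\zeta/J\) therefore grows by a factor at most \(1+C/n\) per step. It follows that \(d^s\le C(\rho/J+n\eta)\) for \(n\) steps, and that \(d\le Cd_k\) at step \(k\). In particular \(d\) stays small. With \eqref{eq:L1} this proves (b).

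Finally, pull back to time zero the points of the paired curves of step \(n\) that have the same \(\xi_n\), weighted by the common density. This defines \(\Pi\). For such points
\[
 |\xi_k-\tilde\xi_k|\le\lambda|\xi_{k+1}-\tilde\xi_{k+1}|+Cd_k .
\]
Since \(d_k\) is nonincreasing, (a) follows.
\end{proof}

\subsection{Uniform mixing of the frozen tables}
\textit{We upgrade Sinai's theorem to an exponential bound that is uniform in \(t\).} For a single table exponential mixing is due to Young \cite{Y98}, and uniform versions are in \cite{CD09a,DZ13}. We give a short proof for our class of families and observables.

\begin{proof}[\textbf{Proof of Proposition \ref{prop:frozen}(a)}]
Let \(r_t(n)\) be the supremum of \(|\cG(B\circ T_t^n)|\) over \(\cZ(\cG)\le1\), \(\|B\|\le1\) and \(\nu_t(B)=0\). Let \(r(n)=\sup_tr_t(n)\), and set \(r(n)=1\) for \(n<0\). By Proposition \ref{prop:growth}, \(r_t(n')\le Cr_t(n)\) for \(n'\ge n\).

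We first show that \(r(n)\to0\). By \eqref{eq:crude}, with an error \(O(\rho)\) we may replace \(\cG\) by the average of its translates against \(\mathsf k_\rho\), and then \(B\) by \(\sS_\rho B\). The \(\nu_t\)-mean of \(\sS_\rho B\) is \(O(\rho)\) for the same reason. With another error \(O(\rho)\) we cut off the initial density near \(|\vf|=\pi/2\). So \(r_t(n)\) is at most \(C\rho\) plus the largest covariance at time \(n\) of two functions with Lipschitz norm at most \(C\rho^{-4}\).

For fixed \(t\) and \(\rho\), this largest covariance tends to zero by mixing and the Arzel\`a--Ascoli theorem. For fixed \(n\) and \(\rho\), it is continuous in \(t\) by \eqref{eq:lipt}. Compactness in \(t\) now gives \(r(n)\to0\).

Next let \(\rho=\theta^j\) and \(\hat B=\sS_\rho(B\circ T_t^n)\). The values and the derivatives of \(\hat B\) are integrals of \(B\circ T_t^n\) against families with \(\cZ\le C\rho^{-2}\). Hence \(\|\hat B\|\le C\rho^{-2}r(n)\).

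Let \(\cG'\) be a family with \(\cZ(\cG')\le C\), and couple it with its translates. The \(k\)-th defects have mass at most \(C\rho\theta^k\). After \(k+j\) more steps they have \(\cZ\le C\rho\theta^k\), by Proposition \ref{prop:growth}. The coupled part contributes \(O(\rho\theta^n)\). Therefore
\[
 |\cG'(B\circ T_t^n)-\cG'(\hat B)|\le C\rho\sum_{k\ge0}\theta^kr(n-2k-j).
\]
Using this for \(\cG'=T_t^m\cG\) and for \(\cG'=\nu_t\), we obtain
\[
 r(n+m)\le C\rho^{-2}r(m)r(n)+C\rho\sum_{k\ge0}\theta^kr(n-2k-j).
\]
Choose \(j\) so that \(C\rho\sum_k\theta^{k/2}\le1/4\), and then \(m\) so that \(C\rho^{-2}r(m)\le1/4\). Finally choose \(\theta_1<1\) with \(\theta_1^4\ge\theta\) and \(\theta_1^{m+j}\ge1/2\). Induction gives \(r(n)\le C\theta_1^n\), and we rename \(\theta_1\) as \(\theta\).
\end{proof}

\subsection{Equidistribution of the collision times}
\textit{We show that the flight times do not concentrate near a lattice.} We fix \(t\) and write \(T=T_t\), \(\nu=\nu_t\) and \(Ug=e^{i\omega\tau}g\circ T\).

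\begin{lemma}\label{lem:nonlattice}
Let \(J^{-1}\le|\omega|\le J\). Let \(f,g\) have modulus at most one and Lipschitz constants at most \(J^{11}\). Then, for \(J\) large,
\[
 |\nu(f\,U^{2L}g)|\le1-c\min\{1,\omega^2\}.
\]
\end{lemma}
\begin{proof}
After multiplying \(f\) by a phase, write \(\nu(fU^{2L}g)=1-\kappa\). We first treat the case \(|\omega|\ge\omega_0\), for a large constant \(\omega_0\). There we only use that the Lipschitz constants are polynomial in \(J\).

Let \(G=U^Lg\), and let \(\Phi\) be the complex conjugate of \((fe^{i\omega\tau^{(L)}})\circ T^{-L}\). Since \(\nu(\bar\Phi G)=1-\kappa\), we have
\begin{equation}\label{eq:almost}
 \nu(|\Phi-G|)\le\sqrt{2\kappa},\qquad\nu(|G|)\ge1-\kappa .
\end{equation}

Consider the one-form \(\Lambda=R\sin\vf\,d\alpha\) and a vector \(h\) with \(J^{-1}\le|h|\le1\). Represent \(\nu\) as the image under \(T^L\) of its family of lines, and couple this family with its translate by \(h\) for \(L\) steps. A coupled pair has the form \((y,\tilde y)\) with \(\tilde y=y^*+h\), where \(y^*\) lies on the same curve as \(y\) and \(|y-y^*|\le C|h|\).

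The forward orbits of \(y,\tilde y\) approach each other exponentially, and so do the backward orbits of \(y,y^*\). The length of a flight is a smooth function of its endpoints, with differential \eqref{eq:contact}. When we sum its Taylor expansions along these orbits, the first order terms telescope. Up to negligible errors, we get
\begin{align*}
 G(\tilde y)&=G(y)e^{-i\omega\Lambda_y(\tilde y-y)}+O(|\omega||h|^2),\\
 \Phi(y^*)&=\Phi(y)e^{-i\omega\Lambda_y(y^*-y)}+O(|\omega||h|^2).
\end{align*}
Under \(\Pi\), the laws of \(y\) and of \(y^*\) are within \(C|h|\) of \(\nu\) in total variation. With \eqref{eq:almost}, this gives
\begin{equation}\label{eq:parallel}
 \int\bigl|G(y+h)e^{i\omega\Lambda_y(h)}-G(y)\bigr|\,d\nu\le C\bigl(\sqrt\kappa+|h|+|\omega||h|^2\bigr).
\end{equation}

Let \(r=c_2|\omega|^{-1/2}\), with \(c_2\) small and fixed. Starting from a point \(y\) with \(|\vf|\le\pi/3\), go around a coordinate square of side \(r\) in \(4n\) equal steps, and apply \eqref{eq:parallel} at each step. In this region the translates of \(\nu\) are comparable with \(\nu\). The accumulated phase is \(\omega\Omega(y)+O(|\omega|r^2/n)\), where \(\Omega(y)=\oint\Lambda\). By Stokes' theorem \(|\Omega|=\iint R\cos\vf\asymp r^2\), so that \(c\le|\omega\Omega|\le1\). If \(\kappa\le1/2\), we conclude that
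\[
 c\le\int_{|\vf|\le\pi/3}|G|\,|e^{i\omega\Omega}-1|\,d\nu\le C\bigl(n\sqrt\kappa+\omega_0^{-1/2}+n^{-1}\bigr).
\]
Taking \(n\) and \(\omega_0\) large, we obtain \(\kappa\ge c\).

If \(|\omega|<\omega_0\), let \(k=\lceil\omega_0/|\omega|\rceil\) and \(\Xi=fU^{2L}g\). Then
\[
 \nu(|1-\Xi^k|)\le k\,\nu(|1-\Xi|)\le k\sqrt{2\kappa}.
\]
The function \(\Xi^k\) has the same form as \(\Xi\), with \(f^k,g^k\) and the frequency \(k\omega\). By the first case \(k\sqrt{2\kappa}\ge c\), that is, \(\kappa\ge c\omega^2\).
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:frozen}(b)}]
Let \(\delta=J^{-10}\) and \(\sS=\sS_\delta\). If \(|f|\le1\), then \(|\sS f|\le1\) and \(\sS f\) has Lipschitz constant at most \(C/\delta\). The density of \(\nu\), extended by zero, is Lipschitz, and \(\mathsf k\) is even. Hence \(\nu(f_1\sS f_2)=\nu(f_2\sS f_1)+O(\delta)\) whenever \(|f_1|,|f_2|\le1\). By duality and Lemma \ref{lem:nonlattice},
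\[
 \nu(|\sS U^{2L}\sS f|)\le\bigl(1-c\min\{1,\omega^2\}+C\delta\bigr)\sup|f| .
\]
By part (a), applied to the family that defines the outer smoothing,
\[
 \sup|\sS U^L\sS f|\le\sup\sS\bigl((\sS|f|)\circ T^L\bigr)\le\nu(|f|)+C\delta\sup|f| .
\]
So the operator \(\mathcal K=(\sS U^L\sS)(\sS U^{2L}\sS)\) has norm at most \(1-c\min\{1,\omega^2\}\) on bounded functions. Write \(m=m_0+3Lk\) with \(0\le m_0<3L\). The lower bound on \(m\) gives \(\sup|\mathcal K^kg|\le e^{-cL}\sup|g|\), and this factor is negligible.

It remains to compare \(\cG(U^mg)\) with \(\cG(U^{m_0}\mathcal K^kg)\). We insert the operators \(\sS\) one at a time, from left to right. Acting on a family, \(\sS\) increases neither the mass nor \(\cZ\). The operator \(U\) preserves the mass and replaces \(\cZ\) by at most \(\theta\cZ+C(1+|\omega|)|\cG|\). So at each insertion the family on the left has \(\cZ\le CJ\cZ(\cG)\). The function on the right is \(U^jg\) with \(j\le J\), an observable of norm at most \(CJ^2\|g\|\). By \eqref{eq:crude}, each insertion costs at most \(C\delta J^3\|g\|\cZ(\cG)\). There are at most \(J\) insertions, and the claim follows.
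\end{proof}

\end{document}
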